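\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\PG{\mathbf{PG}}
\def\GF{\mathrm{GF}}
\def\PSL{\mathrm{PSL}}
\def\cS{\mathcal{S}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cC{\mathcal{C}}
\def\ar#1{\langle #1\rangle}
\def\prf{\noindent{\em Proof}\quad}
\def\eop{\hspace*{\fill}$\blacksquare$\medskip}

\title{Generalized quadrangles with a line of coregular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
J. A. Thas classified the finite translation generalized quadrangles having a regular line which misses the translation point, provided the kernel has at least 3 elements. We remove the condition on the kernel, and also the assumption that there is a translation group: we classify all finite thick generalized quadrangles with a line $L$ such that every line meeting $L$ is regular. In particular, a finite thick generalized quadrangle all of whose lines are regular is $Q(4,s)$ or $Q(5,s)$. For translation generalized quadrangles of order $(s,s^2)$ we give a second proof, free of group theory and valid for every kernel.
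\end{abstract}

\maketitle

\section{Introduction}

In 1970 Benson proved that a finite generalized quadrangle of order $s>1$ all of whose lines are regular is the quadric $Q(4,s)$; see 5.2.1 of \cite{PT}. All lines of $Q(5,s)$ are regular as well, but the known characterizations of this quadrangle by regularity need further hypotheses. For instance, Thas and Van Maldeghem \cite{TVM} add the axiom of Veblen for the associated dual nets. Struyve and Van Maldeghem \cite{SV} use similar axioms for quadrangles of mixed type.

A related question arose when Payne and Thas \cite{PT} sought a geometric proof of the classification of the finite Moufang quadrangles, which follows from the theorem of Fong and Seitz \cite{FS}. They were left with the quadrangles of order $(s,s^2)$ in which each point is a translation point. Kantor \cite{K91} and K. Thas \cite{KT02} settled this case with the help of results on 2-transitive groups. In 2022 J. A. Thas \cite{T22} gave a geometric treatment and proved more: he classified the translation generalized quadrangles with a regular line not through the translation point. His proof excludes the kernel $\GF(2)$. The goodness criterion in his recent paper \cite[Theorem 6.4]{T26} excludes it too.

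In the situation of \cite{T22} there is a line $L$ such that all lines meeting $L$ are regular. Our main result, Theorem \ref{main}, is that this combinatorial property alone suffices, in a finite thick quadrangle of any order $(s,t)$. No collineation is assumed, and $s$ is not assumed to be a prime power. Every point of $L$ turns out to be a translation point, and the quadrangle is $Q(4,s)$, $Q(5,s)$, or one of the quadrangles of odd order associated with semifield flocks. Consequently the theorem of \cite{T22} holds for every kernel, and Benson's theorem extends to all orders. For earlier work on lines of translation points or elation points we refer to K. Thas \cite{KT02,KT06}.

The proof takes place in the net defined by $L$. A triangle of this net carries a permutation which behaves like an area, and regularity says that the area depends only on base and height. Arguments modelled on Euclid I.37 and VI.2 then produce Moufang sets on $L$. We identify these by the theorem of Hering, Kantor and Seitz \cite{HKS} and Shult \cite{Sh}, a tool brought into this subject in \cite{K02,KT02}, and we deduce the axiom of Veblen. In Section 7 we avoid that theorem for translation generalized quadrangles of order $(s,s^2)$. This removes the last exception from the geometric proof of the Moufang theorem in \cite{PT,T22}.

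\section{Finite generalized quadrangles}

\subsection{Definitions and parameters}
In a {\em generalized quadrangle} (GQ) $\cS$ of order $(s,t)$ each line has $s+1$ points, each point is on $t+1$ lines, two points are on at most one line, and a point off a line is collinear with exactly one point of that line. In particular there are no triangles. All our GQ are finite and thick, that is, $1<s,t<\infty$. Notation is that of \cite{PT}.

We have $t\le s^2$. If $t=s^2$, then any three pairwise noncollinear points have exactly $s+1$ common neighbours. If $s=2$, then $\cS$ is $Q(4,2)$ or $Q(5,2)$. See 1.2.3, 1.2.4 and 6.1 of \cite{PT}.

\subsection{Regularity}\label{reg}
A pair $\{M,N\}$ of disjoint lines is {\em regular} if $|\{M,N\}^{\perp\perp}|=s+1$. Then $\{M,N\}^\perp$ and $\{M,N\}^{\perp\perp}$ are the two reguli of an $(s+1)\times(s+1)$ {\em grid}. A line is {\em regular} if it forms a regular pair with each line disjoint from it, and a point is {\em coregular} if all lines through it are regular.

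If there is a regular line, then $s\le t$. If $s=t$ and all points of some line are coregular, then $\cS\cong Q(4,s)$. See 1.3.6 and 5.2.1 of \cite{PT}.

\section{Translation generalized quadrangles}

\subsection{Symmetries and translations}
A {\em symmetry} about a line $M$ is a collineation fixing each line which meets $M$. The line is an {\em axis of symmetry} if it has $s$ symmetries, the largest possible number. Symmetries about distinct concurrent lines commute, since their commutator is a symmetry about both lines and so is trivial.

A point $p$ is a {\em translation point}, and $\cS$ a {\em translation generalized quadrangle} (TGQ) with base point $p$, if some abelian group of collineations fixes $p$ linewise and acts regularly on the points not collinear with $p$. Such a point is coregular. See Chapter 8 of \cite{PT}.

\subsection{Eggs}
A TGQ of order $(s,s^2)$ is isomorphic to $T(\cO)$ for an {\em egg} $\cO$ of $\PG(4n-1,q)$, where $s=q^n$ and $\GF(q)$ is any subfield of the {\em kernel}; see 8.7.1 of \cite{PT}. Here the translation group is a vector space of dimension $4n$ over $\GF(q)$. The elements of $\cO$ are the groups of symmetries about the $s^2+1$ lines through $p$. They have dimension $n$, and any three are independent. Each lies in a {\em tangent space} of dimension $3n$ meeting the other elements trivially. The tangent spaces form an egg $\cO^\star$ in the dual space (8.7.2 of \cite{PT}), and $T(\cO^\star)$ is the {\em translation dual} of $T(\cO)$.

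The egg is {\em good} at an element if the span of that element and any two others contains exactly $s+1$ elements of $\cO$.

\begin{theorem}\label{eggs}
Let $\cO$ be an egg of $\PG(4n-1,q)$, and put $s=q^n$.
\begin{itemize}
\item[(i)] {\rm (Thas \cite{T94,T99}; see also \cite[Section 4]{T22})} If $q$ is odd and $\cO$ is good at some element, then $T(\cO^\star)$ is the point-line dual of the GQ of a semifield flock.
\item[(ii)] {\rm (Brown and Lavrauw \cite{BL})} If $q$ is even and $T(\cO)$ has a subquadrangle $Q(4,s)$ containing the base point, that is, if $\cO$ contains a pseudo-conic, then $T(\cO)\cong Q(5,s)$.
\item[(iii)] {\rm (5.1.12 of \cite{TTVM})} If $q$ is odd and $\cO$ is good at two elements, then $T(\cO)\cong Q(5,s)$.
\end{itemize}
\end{theorem}

\section{Nets and Moufang sets}

A {\em net} of order $t$ and degree $s+1$ has $t^2$ points and $s+1$ parallel classes of $t$ lines. Each class partitions the points, and lines of different classes meet in exactly one point. The dual net satisfies the {\em axiom of Veblen} if the following holds in the net.
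\begin{itemize}
\item[(V)] If $A,B$ are distinct points of a line $M$, and $C,C'$ are distinct points off $M$, each joined to both $A$ and $B$, then $C$ and $C'$ are joined.
\end{itemize}

\begin{theorem}[Thas and De Clerck \cite{TDC}]\label{tdc}
Suppose a net of order $t$ and degree $s+1$, with $t>s>2$, satisfies {\rm (V)}. Then $s$ is a prime power, and there is a vector space $V$ over $\GF(s)$ such that the points of the net are the pairs $(x,w)\in V\times V$ and its lines are given by $x=\mathrm{const}$ and by $w-ux=\mathrm{const}$, $u\in\GF(s)$.
\end{theorem}

In this model any given parallel class may be taken as the class $x=\mathrm{const}$.

A {\em Moufang set} is a set $X$, $|X|\ge3$, with permutation groups $U_x$, $x\in X$, such that each $U_x$ fixes $x$, is regular on $X\setminus\{x\}$, and permutes the groups $U_y$ by conjugation; see \cite{DS}. The finite Moufang sets are known. They are sharply 2-transitive or belong to $\PSL_2$, or else they are of unitary, Suzuki or Ree type and have nonabelian groups $U_x$. So we have the following.

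\begin{theorem}[Hering, Kantor and Seitz \cite{HKS}, Shult \cite{Sh}]\label{hks}
Consider a Moufang set with $|X|=s+1$ and abelian groups $U_x$, and let $G=\ar{U_x: x\in X}$. Then either $G$ is sharply $2$-transitive, or $X$ can be identified with $\GF(s)\cup\{\infty\}$ so that $G=\PSL_2(s)$ and $U_\infty$ is the group of translations.
\end{theorem}

\section{Generalized quadrangles with a line of coregular points}

\subsection{Introduction}
Throughout this section $\cS$ is a GQ of order $(s,t)$, and $L$ is a line all of whose points are coregular. Let $X$ be the point set of $L$. Maps act on the right.

A grid containing $L$ will be called a {\em node}. A line other than $L$ which meets $L$ will be called a {\em rail}, and its {\em type} is its point on $L$. A node is {\em on} a rail if it contains that rail. Nodes and rails are the points and lines of a net of order $t$ and degree $s+1$, in which two rails are parallel if and only if they have the same type; see 1.3.1 of \cite{PT}. The rail joining two nodes $A,B$, if there is one, is denoted by $AB$. Each point off $L$ lies on a unique rail, and has by definition the type of that rail.

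For a node $A$, let $F_A$ be the set of the $s$ lines of $A$ disjoint from $L$. Each line disjoint from $L$ belongs to exactly one $F_A$. If $A$ and $B$ are on a rail $M$, let $\pi_{AB}:F_A\to F_B$ be the bijection matching lines through the same point of $M$. Then
\begin{equation}\label{flat}
\pi_{AB}\pi_{BC}=\pi_{AC}\qquad\text{if $A,B,C$ are on one rail.}
\end{equation}
For $A\ne B$, lines $N\in F_A$ and $N'\in F_B$ meet if and only if $A,B$ are joined and $N'=N\pi_{AB}$. As $\cS$ has no triangles, $\pi_{AB}\pi_{BC}\pi_{CA}$ fixes no element if $A,B,C$ are pairwise joined but not on one rail.

The regularity of the rails is used through the next lemma. For a TGQ, its incidence statement is condition (T1) of \cite{T26}.

\begin{lemma}\label{cav}
Let $M,K$ be distinct parallel rails, with $A,B$ on $M$ and $C,C'$ on $K$. Suppose that $A$ is joined to $C$ and $C'$, and that $B$ is joined to $C$. Then $B$ is joined to $C'$, and
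\[
\pi_{AC}\pi_{CB}=\pi_{AC'}\pi_{C'B}.
\]
\end{lemma}
\prf
We may assume $A\neq B$. Let $N\in F_A$, $N''=N\pi_{AC}$ and $N'=N''\pi_{CB}$. The lines $M$ and $N''$ are disjoint, and so are $N$ and $K$. Each of $N,N',K$ meets both $M$ and $N''$. Since $M$ is regular, every line meeting $N$ and $K$ also meets $N'$. This applies to the line $N\pi_{AC'}\in F_{C'}$. Hence $C'$ is joined to $B$, and $N\pi_{AC'}\pi_{C'B}=N'$. \eop

\subsection{Areas}
Fix a node $O$. A {\em neighbour} is a node $B\neq O$ joined to $O$, and its {\em type} is that of $OB$. A rail is {\em outer} if $O$ is not on it. We use the following notation.
\begin{itemize}
\item If $K$ is an outer rail and $x$ is not its type, then $K_x$ is the unique neighbour of type $x$ on $K$.
\item If $B$ is a neighbour and $y$ is not its type, then $B_y$ is the outer rail of type $y$ through $B$, and $B_{xy}=(B_y)_x$ for $x\neq y$.
\end{itemize}
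Let $\Lambda$ be the bipartite incidence graph of neighbours and outer rails. An edge $(B,K)$ of $\Lambda$ is a {\em flag}. Fix a connected component $\Lambda_0$ of $\Lambda$. It contains neighbours and rails of every type.

For neighbours $B,C$ on a common rail, define the {\em area}
\[
\ar{B,C}=\pi_{OB}\pi_{BC}\pi_{CO}\in\mathrm{Sym}(F_O).
\]
Then $\ar{C,B}=\ar{B,C}^{-1}$, and $\ar{B,C}\ar{C,D}=\ar{B,D}$ if $B,C,D$ are on one rail. For a flag $(B,K)$ the $s$ areas $\ar{B,K_x}$ are distinct.

A neighbour $B$ and an outer rail $K$ of the same type $p$ are {\em partners} if $B$ is joined to some $K_x$. Partners lie in the same component of $\Lambda$. By Lemma \ref{cav}, the nodes of $K$ joined to $B$ are then exactly the $s$ neighbours $K_x$, and
\begin{equation}\label{height}
\ar{B,K}:=\ar{B,K_x}\quad\text{does not depend on $x$.}
\end{equation}
Let $\tau(B,K)$ be the permutation of $X$ which fixes $p$ and sends each $x\ne p$ to the type of the rail $BK_x$. It has no fixed point other than $p$. Put
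\begin{align*}
U(B)&=\{1\}\cup\{\tau(B,K): K\text{ a partner of }B\},\\
V(K)&=\{1\}\cup\{\tau(B,K): B\text{ a partner of }K\}.
\end{align*}
Let $x,y\in X\setminus\{p\}$ be distinct. Given $B$, exactly one partner $K$ satisfies $x\tau(B,K)=y$, namely the rail of type $p$ through $B_{xy}$. Given $K$, exactly one partner $B$ does so, namely the node where the rail of type $y$ through $K_x$ meets the rail of type $p$ through $O$. So $B$ and $K$ have $s-1$ partners each, and $U(B)$ and $V(K)$ are sharply transitive on $X\setminus\{p\}$.

\begin{lemma}\label{group}
The set $V(K)$ is a group. There is an injective homomorphism $\varphi_K:V(K)\to\mathrm{Sym}(F_O)$ such that, for all $x\neq p$, all $\tau\in V(K)$ and all partners $B$ of $K$,
\[
\varphi_K(\tau)=\ar{K_x,K_{x\tau}},\qquad \varphi_K(\tau(B,K))=\ar{B,K}.
\]
The image $H$ of $\varphi_K$ is the same for all $K$ in $\Lambda_0$.
\end{lemma}
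\prf
Let $\tau=\tau(B,K)$ and $y=x\tau$. The rail $B_y$ contains $B$ and $K_x$, so it is a partner of $K_y$. By \eqref{height}, $\ar{K_y,K_x}=\ar{K_y,B}$. Thus $\ar{K_x,K_{x\tau}}=\ar{B,K}$ for all $x$, and $\varphi_K$ is well defined and injective.

For $\tau,\tau'\in V(K)$ we get $\ar{K_x,K_{x\tau\tau'}}=\varphi_K(\tau)\varphi_K(\tau')$ for all $x$. Choose $\tau''\in V(K)$ agreeing with $\tau\tau'$ at one point other than $p$. Then $\varphi_K(\tau'')=\varphi_K(\tau)\varphi_K(\tau')$. Hence $\ar{K_x,K_{x\tau''}}=\ar{K_x,K_{x\tau\tau'}}$ for all $x$, and $\tau''=\tau\tau'$.

Finally let $(B,K)$ be a flag. The image of $\varphi_K$ consists of the areas $\ar{B,K_x}$. The $s-1$ neighbours $K_x\neq B$ lie on the $s-1$ partners of $B$, one on each. So the image consists of $1$ and the areas $\ar{B,K'}$, with $K'$ a partner of $B$. It is therefore the same for all outer rails through $B$, and hence for all rails of $\Lambda_0$. \eop

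The next lemma is the key step. It is an area proof of the theorem of Thales.

\begin{lemma}\label{thales}
Let $K,K'$ be distinct partners of $B$. Then $K$ and $K'$ have a common partner $B'$ with
\[
\tau(B',K)=\tau(B,K')\quad\text{and}\quad\ar{B',K'}=\ar{B,K}.
\]
Consequently $U(B)=V(K)$ whenever $B$ and $K$ are partners.
\end{lemma}
\prf
Let $p$ be the type of $B$. Fix $x\neq p$, and put $C=K_x$ and $D=K'_x$. Let $B'$ be the partner of $K$ with $x\tau(B',K)=x\tau(B,K')$. Then $CB'$ and $DB$ are distinct parallel rails. The node $C$ is joined to $B$ and $D$, and $B'$ is joined to $B$. By Lemma \ref{cav}, $B'$ is joined to $D$, and $\pi_{CB}\pi_{BB'}=\pi_{CD}\pi_{DB'}$. So $B'$ is a partner of $K'$, and by \eqref{flat}
\[
\ar{C,B}=\pi_{OC}\pi_{CB}\pi_{BB'}\pi_{B'O}=\pi_{OC}\pi_{CD}\pi_{DB'}\pi_{B'O}=\ar{D,B'}.
\]
Hence $\ar{B',K'}=\ar{B,K}$. By Lemma \ref{group} at most one partner of $K'$ satisfies this equation. So $B'$ does not depend on $x$, and $\tau(B',K)=\tau(B,K')$.

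It follows that $U(B)\subseteq V(K)$. Both sets have $s$ elements, so they are equal. \eop

\begin{lemma}\label{abelian}
The group $H$ is abelian.
\end{lemma}
\prf
Let $B$ be a neighbour of type $p$, and let $y,z\ne p$ be distinct. Put $E=B_{zy}$ and $E'=B_{yz}$. Then $E$ is a partner of $B_z$, and $E'$ is a partner of $B_y$. By \eqref{height}, $\ar{E,B}=\ar{E,E'}$ and $\ar{E',B}=\ar{E',E}$. Hence
\begin{equation}\label{anti}
\ar{B,B_{zy}}=\ar{B_{yz},B}.
\end{equation}

Now let $a,b\in H$ with $a,b,ab\neq1$; all other pairs commute trivially. Take a flag $(B,K)$ of $\Lambda_0$, with $B$ of type $p$ and $K$ of type $y$. Choose a neighbour $C$ on $K$ with $\ar{B,C}=a$, and a partner $A$ of $K$ with $\ar{A,K}=b$. Let $z$ be the type of $AC$, and put $E=K_z$. By Lemma \ref{group}, $\ar{C,E}=b$. So $\ar{B,E}=ab\ne1$, whence $z\ne p$ and $E=B_{zy}$.

Put $E'=B_{yz}$. This is a partner of $K$, so \eqref{height} and \eqref{anti} give $\ar{E',C}=\ar{E',B}=ab$. The rails $AC$ and $BE'$ are distinct and parallel. Both $A$ and $C$ are joined to $B$, and $A$ is joined to $E'$, since $O,A,E'$ are on one rail. By Lemma \ref{cav}, $\pi_{AB}\pi_{BC}=\pi_{AE'}\pi_{E'C}$. Therefore
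\[
ba=\ar{A,B}\ar{B,C}=\pi_{OA}\pi_{AB}\pi_{BC}\pi_{CO}=\pi_{OA}\pi_{AE'}\pi_{E'C}\pi_{CO}=\ar{E',C}=ab.
\]
\eop

\subsection{Moufang sets on $L$}
For a flag $f=(B,K)$ of $\Lambda_0$, define a bijection $\beta_f:X\to H\cup\{\infty\}$ by sending the type of $K$ to $\infty$ and every other $x$ to $\ar{B,K_x}$. It sends the type of $B$ to $1$. By Lemma \ref{group},
\begin{equation}\label{beta}
\beta_f(x\tau)=\beta_f(x)\varphi_K(\tau)\qquad(\tau\in V(K)),
\end{equation}
where $\infty\cdot h=\infty$. So $V(K)$ is the pull-back under $\beta_f$ of the group of translations of $H$.

\begin{lemma}\label{moufang}
There is a Moufang set $(X,(U_x)_{x\in X})$ with abelian groups $U_x$ such that $U(B)=V(K)=U_x$ for all $B,K$ of type $x$ in $\Lambda_0$. For any flags $f,f'$ of $\Lambda_0$ there is an element $g$ of $G=\ar{U_x:x\in X}$ with $\beta_{f'}(xg)=\beta_f(x)$ for all $x\in X$.
\end{lemma}
\prf
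To a neighbour $B$ of type $p$ attach the family given by $U_p=U(B)$ and $U_y=V(B_y)$ for $y\ne p$. To an outer rail $K$ of type $r$ attach the family given by $U_r=V(K)$ and $U_y=U(K_y)$ for $y\ne r$. If $(B,K)$ is a flag, the two families agree at $p$ and $r$ by definition. They agree at any other $y$ by Lemma \ref{thales}, as $K_y$ and $B_y$ are partners. So the family is constant on $\Lambda_0$. Its members are isomorphic to $H$, hence abelian.

Let $B$ have type $p$. For distinct $x,y\ne p$ we have
\begin{equation}\label{delta}
\beta_{(B,B_y)}(x)=\ar{B,K},\quad\text{where $K$ is the partner of $B$ with }x\tau(B,K)=y.
\end{equation}
Let $\sigma\in U_p$. Since $\sigma$ commutes with $\tau(B,K)$, it follows that
\[
\beta_{(B,B_{y\sigma})}(x\sigma)=\beta_{(B,B_y)}(x),
\]
and this is also true for $x=p$ and $x=y$. By \eqref{beta}, $\sigma^{-1}U_y\sigma=U_{y\sigma}$. So we have a Moufang set, and the last assertion holds for flags sharing a neighbour.

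If $\sigma\in V(K)$, then Lemmas \ref{group} and \ref{abelian} give $\ar{K_{y\sigma},K_{x\sigma}}=\ar{K_y,K_x}$. So the last assertion holds for flags sharing a rail. As $\Lambda_0$ is connected, it holds in general. \eop

From now on, up to Section \ref{mainsec}, we assume $s\ge3$.

\begin{lemma}\label{psl}
The Moufang set of Lemma \ref{moufang} is that of $\PSL_2(s)$.
\end{lemma}
\prf
By Theorem \ref{hks} we may assume that $G$ is sharply 2-transitive. If two flags of $\Lambda_0$ have the same ordered pair of types, then the element $g$ of Lemma \ref{moufang} fixes both types, so $g=1$. By \eqref{beta}, all rails $K$ of a given type $p$ in $\Lambda_0$ have the same map $\varphi_K=\varphi$.

Fix $B$ of type $p$ in $\Lambda_0$, and $y\ne p$. Define $\iota:X\to H\cup\{\infty\}$ by $\iota(p)=\infty$ and $\iota(y\tau^{-1})=\varphi(\tau)$ for $\tau\in U_p$. Then $U_p$ is the pull-back under $\iota$ of the translations of $H$. By \eqref{delta}, $\beta_{(B,B_y)}$ agrees with $\iota$, except that the values at $p$ and $y$ are interchanged. Hence $U_y=(p\;y)U_p(p\;y)$. For $1\neq\sigma\in U_p$, the element $\sigma^{-1}(p\;y)\sigma(p\;y)$ of $G$ is a 3-cycle, and so fixes $s-2$ points. Thus $s=3$ and $G=A_4=\PSL_2(3)$. \eop

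\subsection{Planes and subquadrangles}

\begin{lemma}\label{complete}
All partners of a neighbour $B$ have the same set of partners.
\end{lemma}
\prf
Let $\Lambda_0$ be the component of $B$. Identify $X$ with $\GF(s)\cup\{\infty\}$ so that $B$ has type $\infty$, and identify $U_\infty$ with the additive group of $\GF(s)$. Identify $H$ with this group by means of $\varphi_{K^0}$, for one rail $K^0$ of type $\infty$ in $\Lambda_0$. Then $\beta_f$ is the identity for $f=((K^0)_0,K^0)$. By Lemma \ref{moufang}, every $\beta_f$ is a fractional linear map.

If $K$ in $\Lambda_0$ has type $\infty$, then the maps $\beta_{(C,K)}$ fix $\infty$. So by \eqref{beta}, $\varphi_K(\tau)=c_K\tau$ for a constant $c_K\neq0$. The map $\beta_{(B,B_0)}$ interchanges $0$ and $\infty$, so it is $x\mapsto -d/x$ for a constant $d\neq0$. By Lemma \ref{group} and \eqref{delta}, each partner $K$ of $B$ satisfies
\[
c_K\,\tau(B,K)=\ar{B,K}=d/\tau(B,K).
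\]

Let $\lambda$ generate the multiplicative group of $\GF(s)$. Given a partner $K$ of $B$, let $K'$ be the partner with $\tau(B,K')=\lambda\tau(B,K)$. Then $c_K=\lambda^2c_{K'}$. The common partner $B'$ of $K$ and $K'$ provided by Lemma \ref{thales} satisfies $\tau(B',K)=\lambda\tau(B,K)$ and $c_{K'}\tau(B',K')=c_K\tau(B,K)$. Hence
\[
\tau(B',K')=\lambda^2\tau(B,K)=\lambda\tau(B',K).
\]
So we can repeat this step with $B'$ in place of $B$. We obtain common partners of $K$ and $K'$ for which $\tau(\cdot,K)$ takes all the values $\lambda^i\tau(B,K)$. These are all $s-1$ partners of $K$. Thus $K$ and $K'$ have the same partners.

Finally, iterating $K\mapsto K'$ runs through all partners of $B$. \eop

A {\em plane} is an affine subplane of order $s$ of the net. It contains all $s+1$ rails through each of its nodes.

\begin{lemma}\label{planes}
Any two joined nodes lie in a plane, and so do any two parallel rails. The net satisfies {\rm (V)}. Each plane $\Pi$ defines a subquadrangle $\cS_\Pi\cong Q(4,s)$ of $\cS$, whose lines are $L$, the rails of $\Pi$, and the lines of $F_A$ for $A\in\Pi$.
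\end{lemma}
\prf
By Lemma \ref{complete}, the neighbours and outer rails of each type fall into {\em classes}. A class consists of $s-1$ neighbours and $s-1$ rails, each of these neighbours being a partner of each of these rails.

Let $\cC_p$ be a class of type $p$ in $\Lambda_0$. For $y\neq p$, let $\cC_y$ consist of the neighbours $K_y$ and the rails $B_y$, where $K$ and $B$ run over the rails and neighbours of $\cC_p$. There are $s-1$ of each, and $K_y$ is a partner of $B_y$ because it is joined to $B$. So $\cC_y$ is a class. For $z\ne p,y$, the rail of type $z$ through $K_y$ is a partner of $K_z$, and the neighbour of type $z$ on $B_y$ is a partner of $B_z$. So both belong to $\cC_z$. Hence the union of the classes $\cC_x$, $x\in X$, is closed under adjacency, and it equals $\Lambda_0$.

Add to $\Lambda_0$ the node $O$ and the rails through $O$. We get $s^2$ nodes and $s$ rails of each type. Each of these rails carries $s$ of these nodes, and every rail through one of these nodes is present. This is a plane. As $O$ and $\Lambda_0$ were arbitrary, the first assertion follows.

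In (V), the nodes $C$ and $C'$ are intersections of rails of a plane through $A$ and $B$. So they lie in that plane and are joined.

The points on the lines listed for $\cS_\Pi$ are the points of the rails of $\Pi$. Each is on $s+1$ listed lines. Any line joining two of them is listed, because rails of $\Pi$ of different types meet in a node of $\Pi$. So $\cS_\Pi$ is a subquadrangle of order $s$, by 2.3.1 of \cite{PT}. The points of $L$ are coregular in $\cS_\Pi$, and so $\cS_\Pi\cong Q(4,s)$ by Section \ref{reg}. \eop

\subsection{Symmetries}

\begin{lemma}\label{axes}
If $t>s$, then $t=s^2$ and every rail is an axis of symmetry.
\end{lemma}
\prf
Theorem \ref{tdc} applies to the net. So $t$ is a power of $s$, and $t=s^2$.

Let $M$ be a rail of type $p$. Choose the model of Theorem \ref{tdc} so that the rails of type $p$ are given by $x=\mathrm{const}$. This identifies $X\setminus\{p\}$ with $\GF(s)$; let $U$ be the group of translations of $\GF(s)$. Let $A=(x,w)$ and $B=(x,w+d)$ be on $M$, and let $K$ be the parallel rail with first coordinate $x+v$, $v\neq0$. The rail of type $u$ through $A$ and the rail of type $u'$ through $B$ meet on $K$ if and only if $(u-u')v=d$. So we have:
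\begin{itemize}
\item[($*$)] There is a $\tau\in U$ such that, for every node $C$ on $K$ joined to $A$ and $B$, the type of $BC$ is the image under $\tau$ of the type of $AC$.
\end{itemize}

Let $\Omega$ be the set of points not collinear with $p$, and let $\sigma\in U$. For $a\in\Omega$, let $N_a$ be the line through $a$ which meets $M$. It is disjoint from $L$, and it has one point of each type. Define $a\theta$ to be the point of $N_a$ whose type is the image under $\sigma$ of the type of $a$. Then $\theta$ is a permutation of $\Omega$. We extend it to a collineation.

Let $N$ be a line not through $p$, and let $K$ be the line through $p$ meeting $N$. If $K=M$, then $\theta$ fixes $N\cap\Omega$. Otherwise consider the grid containing $M$ and $N$, and let $a,a'\in N\cap\Omega$. The lines $N_a,N_{a'},K$ belong to $\{M,N\}^\perp$. Each line $N_1\neq M$ of $\{M,N\}^{\perp\perp}$ meets $N_a$ and $N_{a'}$ in points of certain types $u$ and $u'$. We claim that $u'=u\tau$, with $\tau\in U$ independent of $N_1$. If $K=L$, then $N_1$ is a rail and $\tau=1$. If $K\neq L$, then $N_a\in F_A$, $N_{a'}\in F_B$ and $N_1\in F_C$, with $A,B$ on $M$ and $C$ on $K$. Here $u$ and $u'$ are the types of $AC$ and $BC$, so the claim follows from ($*$).

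Since $\sigma$ commutes with $\tau$, the points $a\theta$ and $a'\theta$ lie on a common line of $\{M,N\}^{\perp\perp}$. Hence $\theta$ maps $N\cap\Omega$ onto $N'\cap\Omega$ for a line $N'$ which also meets $K$. Thus $\theta$ permutes the lines not through $p$.

Two distinct such lines, both meeting $K$, meet it in the same point if and only if no point of $\Omega$ on the first is collinear with a point of $\Omega$ on the second. This relation is preserved by $\theta$. So $\theta$ extends to the points of $K\setminus\{p\}$, for every line $K$ through $p$. Fixing $p$ and the lines through $p$, we obtain a collineation which fixes every line meeting $M$. These $s$ symmetries form a group isomorphic to $U$. \eop

\subsection{Main theorem}\label{mainsec}

\begin{theorem}\label{main}
Let $\cS$ be a finite thick GQ of order $(s,t)$, and let $L$ be a line all of whose points are coregular. Then $s$ is a prime power, every point of $L$ is a translation point, and one of the following holds.
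\begin{itemize}
\item[(i)] $t=s$ and $\cS\cong Q(4,s)$.
\item[(ii)] $t=s^2$, $s$ is even, and $\cS\cong Q(5,s)$.
\item[(iii)] $t=s^2$, $s$ is odd, and for each base point on $L$ we have $\cS\cong T(\cO)$ with $\cO$ good at the element corresponding to $L$. So $\cS$ is the translation dual of the point-line dual of a semifield flock GQ.
\end{itemize}
\end{theorem}
\prf
By Section 2 we may assume $t>s\ge3$. Then $t=s^2$ by Lemma \ref{axes}. Fix $p\in X$, and let $\Omega$ be the set of points not collinear with $p$. The symmetries about the rails of type $p$ generate an abelian group $T$ fixing $p$ linewise. We show that $T$ is transitive on $\Omega$.

Let $\Pi$ be a plane, and let $M_1,M_2,M_3$ be distinct axes of symmetry through $p$ which belong to $\cS_\Pi$. If $\theta_i$ is a symmetry about $M_i$ and $a\in\cS_\Pi\cap\Omega$, then $a\theta_i$ is on the line through $a$ meeting $M_i$, so it is in $\cS_\Pi$. As there are no triangles, $\theta_1\theta_2\theta_3$ fixes $a$ only if $\theta_1=\theta_2=\theta_3=1$. Since $|\cS_\Pi\cap\Omega|=s^3$, we obtain:
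\begin{itemize}
\item[($**$)] The set $\cS_\Pi\cap\Omega$ is an orbit of the group generated by the symmetries about $M_1,M_2,M_3$.
\end{itemize}

Let $a,a'\in\Omega$ be distinct and collinear. If the line $aa'$ meets a rail of type $p$, then a symmetry about that rail maps $a$ to $a'$. Otherwise $aa'$ meets $L$, so it is a rail and lies in a plane $\Pi$. This plane has $s\ge3$ rails of type $p$, so $a'\in aT$ by ($**$). Two noncollinear points of $\Omega$ have $t+1$ common neighbours, only $s+1$ of which are collinear with $p$. So the collinearity graph on $\Omega$ is connected. Hence $T$ is transitive on $\Omega$, and being abelian it is regular. Thus $p$ is a translation point, and $\cS\cong T(\cO)$.

Any two rails $M,K$ of type $p$ lie in a plane $\Pi$. By ($**$), the span of the elements of $\cO$ corresponding to $L,M,K$ has $\cS_\Pi\cap\Omega$ as an orbit. The elements of $\cO$ in this span are therefore those corresponding to the $s+1$ lines of $\cS_\Pi$ through $p$. So $\cO$ is good at the element corresponding to $L$.

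If $s$ is odd, apply Theorem \ref{eggs}(i). If $s$ is even, apply Theorem \ref{eggs}(ii) to $\cS_\Pi\cong Q(4,s)$, as is done in \cite{T22}. \eop

\begin{remark}
{\rm The list cannot be shortened. All lines of $Q(4,s)$ and $Q(5,s)$ are regular. By K. Thas \cite{KT03}, each quadrangle in (iii) has a line of translation points, and so a line of coregular points.}
\end{remark}

\section{Applications}

First we obtain Theorems 6.22 and 7.5 of \cite{T22} with no condition on the kernel.

\begin{theorem}\label{tgq}
Let $\cS$ be a TGQ with base point $p$, of any order and with any kernel. If some regular line $N$ is not incident with $p$, then the conclusions of Theorem \ref{main} hold for the line $L$ through $p$ which meets $N$.
\end{theorem}
\prf
The lines through $p$ are regular. The translation group is transitive on the lines which meet $L$ and miss $p$, so these are regular too. \eop

\begin{theorem}\label{two}
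A finite thick GQ with two distinct lines of coregular points is isomorphic to $Q(4,s)$ or $Q(5,s)$.
\end{theorem}
\prf
Let $L,L'$ be the two lines. By Theorem \ref{main} we may assume that $s$ is odd and $t=s^2$. If $L$ and $L'$ meet in $p$, then the egg at $p$ is good at two elements, and Theorem \ref{eggs}(iii) applies.

Otherwise choose $p$ on $L$, and let $r$ be the point of $L'$ collinear with $p$. Some translation with base point $p$ maps $L'$ to another line through $r$. This gives two concurrent lines of coregular points, and we are in the first case. \eop

\begin{corollary}
A finite thick GQ all of whose lines are regular is isomorphic to $Q(4,s)$ or $Q(5,s)$. Dually, a finite thick GQ all of whose points are regular is isomorphic to $W(q)$ or $H(3,q^2)$.
\end{corollary}

\section{Every kernel, without group theory}

One aim of \cite{T22} was to avoid results such as Theorem \ref{hks}. The proof below does so for every $q$, including $q=2$. From Section 5 it uses only Lemma \ref{cav}. In this section linear maps are written on the left.

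\begin{theorem}\label{good}
Let $\cS=T(\cO)$ be a TGQ of order $(s,s^2)$ with base point $p$. Suppose a regular line misses $p$ and meets the line $L$ through $p$. Then $\cO$ is good at the element corresponding to $L$.
\end{theorem}
\prf
As in Theorem \ref{tgq}, all points of $L$ are coregular.

{\em Coordinates.} Let $Z\in\cO$ correspond to $L$, and let $A_i$, $i\in I$, be the other elements. Fix one of them, $U=A_o$, and let $W$ be the intersection of the tangent spaces at $Z$ and $U$. The translation group is $Z\oplus W\oplus U$, and $|W|=|I|=s^2$. There are linear maps $f_i,g_i,h_i$, all zero for $i=o$, such that
\[
A_i=\{(g_iu,f_iu,u):u\in U\},
\]
and the tangent space at $A_i$ is $A_i+\{(h_iw,w,0):w\in W\}$. Since $Z,A_i,A_j$ are independent, $f_i-f_j$ is injective for $i\neq j$. So for $u\neq0$ the map $i\mapsto f_iu$ is a bijection $I\to W$. Three tangent spaces meet in a subspace of order $s$, so $h_i\ne0$ for $i\ne o$.

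The rails are the $A_i$ and the cosets $[w,u]=Z+(0,w,u)$. The nodes are the pairs $(i,w)\in I\times W$. The node $(i,w)$ is on the rails $A_i$ and $[w+f_iu,u]$, $u\in U$. The lines of $F_{(i,w)}$ are the cosets $(z,w,0)+A_i$, and we label them by $z\in Z$. With these labels,
\begin{align*}
\pi_{(i,w)(i,w')}&:z\mapsto z+h_i(w'-w),\\
\pi_{(i,w)(j,w')}&:z\mapsto z+(g_i-g_j)u\qquad\text{if }w'-w=(f_i-f_j)u.
\end{align*}

{\em Additivity.} Let $i\ne j$, $u\neq0$ and $d=(f_i-f_j)u$. Apply Lemma \ref{cav} to the rails $[0,0]$ and $[d,0]$, with $A=(i,0)$, $B=(j,0)$, $C=(j,d)$ and $C'=(i,d)$. It gives $(g_i-g_j)u-h_jd=h_id-(g_i-g_j)u$, that is,
\[
2(g_i-g_j)=(h_i+h_j)(f_i-f_j).
\]
For $j=o$ this reads $2g_i=h_if_i$. Substituting back, we find in every characteristic that
\[
h_if_j=h_jf_i\qquad\text{for all }i,j\in I.
\]
Fix $0\ne e\in U$, and identify $I$ with $W$ so that $f_xe=x$. Then $h_xy=h_xf_ye=h_yf_xe=h_yx$. So $(x,y)\mapsto h_xy$ is symmetric, biadditive and nondegenerate. Put $R_ux=f_xu$. Then $h_y(R_ux)=h_x(R_uy)$, which is additive in $x$. By nondegeneracy $R_u$ is additive. Hence $\cR=\{R_u:u\in U\}$ is an additive group of $s$ endomorphisms of $W$. It contains $R_e=1$, and its nonzero elements are invertible.

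{\em Closure.} For $0\ne d\in W$, put $J_d=\{0\}\cup\{c^{-1}d:0\ne c\in\cR\}$. The nodes $(x,0)$ and $(y,d)$ are joined if and only if $x-y\in J_d$. For $x,y\in J_d$, Lemma \ref{cav} applied to $(y,0),(x,0),(0,d),(y,d)$ shows that $x-y\in J_d$.

Let $a,b,a+b$ be nonzero elements of $\cR$, and put
\[
E=a^{-1}-(a+b)^{-1}=a^{-1}b(a+b)^{-1}.
\]
Then $0\ne Ed\in J_d$ for all $d\ne0$. So $W$ is the union of the $s-1$ subgroups $\ker(E-c^{-1})$, $0\ne c\in\cR$, and these meet pairwise trivially. Suppose the largest of them, of order $m$, is not $W$. The $m$ elements of one of its other cosets lie in distinct subgroups of the family, so $m\le s-2$. Then $s^2-1\le(s-1)(m-1)$, which is absurd.

Hence $E^{-1}=ab^{-1}a+a\in\cR$. It follows that $ab^{-1}a\in\cR$ for all $a,b\in\cR$ with $b\neq0$. Taking $a=1$ shows that $\cR$ is closed under inversion. Therefore $aba\in\cR$ for all $a,b\in\cR$.

{\em $\cR$ is a field.} This is a case of the known fact that finite Jordan division algebras are fields. We prove it by the classical argument using Chevalley's theorem. Let $a_1,\ldots,a_\ell$ be a basis of $\cR$ over the prime field $k_0$. Put $k=k_0(\xi_1,\ldots,\xi_\ell)$, with indeterminates $\xi_i$, and let $a=\sum\xi_ia_i$ act on $W\otimes k$. Since $\cR$ contains all $a_iba_i$ and $a_iba_j+a_jba_i$ with $b\in\cR$, every power of $a$ lies in $\cR\otimes k$.

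The minimal polynomial $\mu(Y)$ of $a$, of degree $m$ say, divides $\det(Y-a)$. By Gauss's lemma it is a homogeneous polynomial in $Y,\xi_1,\ldots,\xi_\ell$ over $k_0$. So $\mu(0)$ is a form of degree $m$ dividing $\det a$, and it has no nontrivial zero in $k_0^\ell$. By Chevalley's theorem $m\ge\ell$. Thus $\cR\otimes k=k[a]$. Hence $\cR$ is a commutative ring, and so a field.

Finally, for $i\ne j$, the element $A_x$ lies in $Z+A_i+A_j$ if and only if $\cR(x-i)\subseteq\cR(j-i)$. As $\cR$ is a field, this holds for exactly the $s$ values $x\in i+\cR(j-i)$. Together with $Z$ we get $s+1$ elements of $\cO$. \eop

\begin{remark}
{\rm Suppose every point of a GQ of order $(s,s^2)$ is a translation point. By Theorem \ref{good} its egg is good at each element. As in \cite[Theorem 7.3]{T22}, results 8.7.4(iii) and 3.3.3(iii) of \cite{PT} now show that the GQ is $Q(5,s)$. So the geometric proof of the finite Moufang theorem no longer needs any assumption on the kernel.}
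\end{remark}

\section{Open problems}

We have not been able to weaken the hypotheses in either of the following ways.
\begin{itemize}
\item[(1)] Is a single coregular point of a finite thick GQ always a translation point? For such a point Lemma \ref{cav} is available for one parallel class only, while Section 5 uses all classes.
\item[(2)] In Theorem \ref{tgq}, can the regular line be replaced by one regular pair of lines whose grid misses the base point?
\end{itemize}
Also, case (iii) of Theorem \ref{main} is a reduction to the semifield flocks of odd order, which are not classified here.

\end{document}
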